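\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\tF}{\widetilde F}
\newcommand{\tM}{\widetilde M}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{introtheorem}{Theorem~\ref{thm:main}}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Ann}{Ann}
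\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}

\title{Serre positivity via normal crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the positivity of Serre's intersection
multiplicity, a recent theorem of OpenAI with further proofs by Ma and Lau.
It runs Gabber's argument for nonnegativity in a different ambient scheme,
adapted to the closed fiber of the alteration. The same proof shows that in
complementary dimensions the intersection multiplicity is at least the
product of the Hilbert--Samuel multiplicities, over every regular local ring.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(R,\m,k)$ is a regular local ring and $d=\dim R$.
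If $M$ and $N$ are finite $R$-modules whose supports meet exactly in the
closed point, their intersection multiplicity is
\[
 \chi^R(M,N)=\sum_{q}(-1)^q\,\ell_R\bigl(\Tor_q^R(M,N)\bigr).
\]
Serre \cite{Serre} showed that $\dim M+\dim N\le d$. He conjectured that
$\chi^R(M,N)$ is positive when equality holds and vanishes otherwise, and
he settled the equicharacteristic and unramified cases.
For arbitrary $R$, vanishing is due to Roberts \cite{Roberts} and
Gillet--Soul\'e \cite{GS}. The inequality $\chi^R(M,N)\ge0$ is due to Gabber
\cite{Berthelot,Hochster}, who derived it from de Jong's theorem on
alterations \cite{deJong}.

Positivity was established in 2026 by OpenAI \cite{OpenAI}. That proof and
the shorter one by Ma \cite{Ma} rest on perfectoid rings and descent in
$K$-theory. Lau \cite{Lau} then gave a proof by alterations. He shows that
Gabber's inequality is strict if the sum of the two tangent cones is dense
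in the tangent space, and he reaches this situation on a cover of $R$ with
an action of a symmetric group.

\subsection*{Positivity via nonnegativity on the blowup}

We apply Gabber's inequality to the difference $\chi^R(M,N)-e(M)e(N)$, where
$e$ is the Hilbert--Samuel multiplicity with respect to $\m$.
It is then unnecessary to decide when that inequality is strict.

\begin{introtheorem}
Let $M,N$ be nonzero finite $R$-modules with $\ell_R(M\otimes_RN)<\infty$.
If $\dim M+\dim N=d$, then
\[
 \chi^R(M,N)\ge e(M)\,e(N)>0.
\]
If $\dim M+\dim N<d$, then $\chi^R(M,N)=0$.
\end{introtheorem}

\begin{proof}[Sketch of proof]
Suppose that the dimensions are complementary and that $N=R/Q$ for a prime
$Q\ne\m$. After approximation, $\Spec N$ has a regular alteration $Z$, say
of degree $\delta$, whose closed fiber is a divisor $\sum m_iD_i$ with strict
normal crossings support. A computation with Hilbert polynomials shows that
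\[
 \delta\cdot\bigl(\chi^R(M,N)-e(M)e(N)\bigr)
\]
is the intersection number of $Z$ with the strict transform of $M$ on the
blowup of $\m$. On $Z$, the regular parameters of $R$ factor as
\[
 x_j=u_1^{m_1}\cdots u_s^{m_s}\,v_j,
\]
where $u_i$ is the equation of $D_i$. Now regard the $u_i$ and $v_j$ as fiber
coordinates of a vector bundle over a product of projective spaces. The same
equations define a scheme $W\supseteq Z$, on which the intersection number
can be computed. The divisor $u_i=0$ of $W$ is a vector bundle over a product
of projective spaces \emph{over $k$}, and its vector fields generate the
normal bundle of $Z$ along $D_i$. This is the hypothesis of Gabber's
inequality.
\end{proof}

Thus the criterion for strict inequality, the addition of tangent cones, the
symmetric cover, and the coefficient field of $R/\m^2$ used in \cite{Lau} all
drop out. Beyond textbook material we quote only de Jong's theorem and Artin
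approximation. Neither vanishing nor nonnegativity is assumed.

The lower bound $e(M)e(N)$ was proved by Serre in equal characteristic and by
Skalit \cite{Skalit} in the unramified case, where it was also known to
Gabber. For general $R$ it is the inequality in \cite[Conjecture~I]{Skalit},
and it appears to be new; compare \cite[Introduction]{Caro}. We do not
address the case of equality in that conjecture.

Most of the ingredients are known. The blowup formula of
\S\ref{sec:positivity} is a variant of \cite[Example~20.4.3]{Fulton}, see also
\cite{Tennison}, and nonnegativity on the blowup was conjectured and studied by
Dutta \cite{Dutta}. Sections \ref{sec:approximation} and \ref{sec:gabber}
reprove two steps of Gabber's argument in the form we need. The new step is
Proposition~\ref{prop:embedding}. Its monomial equations are modeled on the
charts of logarithmic geometry \cite{Kato}, and its use of a group action is
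an infinitesimal form of the method of general translates \cite{Kleiman}.

\subsection*{AI disclosure}
The argument and the text were produced by the AI system Claude, starting
from \cite{Lau}. They have not been refereed.

\section{Preliminaries on Rees modules}
\label{sec:rees}

Fix a regular system of parameters $x_1,\ldots,x_d$ of $R$. Nonpositive
powers of an ideal mean the unit ideal. Let $M\ne0$ be a finite $R$-module and
put $c=d-\dim M$. The Rees module
\[
 \tM=\bigoplus_{n\in\ZZ}\m^nM\,u^{-n}\subseteq M[u,u^{-1}]
\]
is a finite graded module over the ring
\[
 S=\widetilde R=R[u,v_1,\ldots,v_d]/(x_1-uv_1,\ldots,x_d-uv_d),
\]
where $\deg u=-1$ and $\deg v_j=1$. The elements $u$ and $u-1$ are
nonzerodivisors on $\tM$, with quotients $\gr_\m M$ and $M$. In particular
$S/uS=k[v_1,\ldots,v_d]$. Every proper graded ideal of $S$ lies in
$(u,v_1,\ldots,v_d)$, so Nakayama's lemma holds for finite graded
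$S$-modules.

Let $\tF$ be a minimal graded free resolution of $\tM$. Then $\tF/u\tF$ is the
minimal resolution of $\gr_\m M$ over $k[v_1,\ldots,v_d]$. Hence $\tF$ is
bounded,
\[
 \tF_q=\bigoplus_{a\ge0}S(-a)^{\beta_{qa}},
\]
and $\tF_0$ is generated in degree zero. The complex $F=\tF/(u-1)\tF$ is a free
resolution of $M$ over $R$. A matrix entry $S(-a)\to S(-a')$ of $\tF$ has the
form $fu^{a'-a}$, where $f\in\m^{a-a'}$ is the corresponding entry of $F$.

\begin{lemma}
\label{lem:hilbert}
Let $P(n)$ be a rational polynomial of degree at most $c$ in which $n^c$ has
coefficient $\lambda/c!$. Then
$\sum_{q,a}(-1)^q\beta_{qa}P(-a)=\lambda\,e(M)$.
\end{lemma}

\begin{proof}
The Hilbert series of $\gr_\m M$ is $h(t)/(1-t)^{\dim M}$ for a polynomial $h$
with $h(1)=e(M)$. Therefore $\sum(-1)^q\beta_{qa}t^a=h(t)(1-t)^c$.
Let $t$ act on polynomials by $P(n)\mapsto P(n-1)$. Then $(1-t)^cP$ is the
constant $\lambda$, and $h(t)$ multiplies constants by $e(M)$. Evaluate at
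$n=0$.
\end{proof}

By a \emph{factorization} on an $R$-scheme $X$ we mean a line bundle $L$ with
sections $u\in\Gamma(X,L)$ and $v_1,\ldots,v_d\in\Gamma(X,L^{-1})$ such that
$x_j=uv_j$ for all $j$. Elements of $S$ of degree $n$ then define sections of
$L^{-n}$. Replacing each $S(-a)$ in $\tF$ by $L^a$, we obtain a complex $\tF_X$
of vector bundles, whose formation commutes with pullback.

A trivialization of $L$ on an open set $U\subseteq X$ gives a morphism
$U\to\Spec S$ and identifies $\tF_U$ with the pullback of $\tF$. We call the
factorization \emph{flat} if $X$ is covered by trivializations for which
these morphisms are flat.

\begin{lemma}
\label{lem:flat}
For a flat factorization on a Noetherian scheme $X$, the complex $\tF_X$
resolves a coherent sheaf whose support has codimension at least $c$.
\end{lemma}

\begin{proof}
No associated prime of $\tM$ contains $u$, and $\tM[u^{-1}]=M[u,u^{-1}]$.
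So the support of $\tM$ has codimension $c$ in $\Spec S$. Flat pullback is
exact and, by going down, does not decrease codimension.
\end{proof}

\section{Approximation}
\label{sec:approximation}

As in \cite{Lau}, we call $R$ \emph{geometric} if it is a localization of an
algebra of finite type over a complete discrete valuation ring. The reduction
to this case is standard \cite[\S6.1.2]{Berthelot}, \cite{Hochster}. We give a
proof that also keeps track of $e(M)$ and $e(N)$.

\begin{lemma}
\label{lem:approximation}
Let $M,N$ be nonzero finite $R$-modules with $\ell_R(M\otimes_RN)<\infty$.
There are a geometric regular local ring $R'$ of dimension $d$ with
algebraically closed residue field, and finite $R'$-modules $M',N'$ with the
same Hilbert functions as $M,N$, such that $\Tor_q^{R'}(M',N')$ and
$\Tor_q^R(M,N)$ have the same length for all $q$.
\end{lemma}

\begin{proof}
A flat local extension whose maximal ideal is generated by $\m$ preserves all
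these numbers. So we may assume that $R$ is complete and $k$ is algebraically
closed \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. By Cohen's theorem,
$R=V[[x_1,\ldots,x_d]]/(\xi)$, where $V$ is a complete discrete valuation ring
with residue field $k$, and $\xi\in\n\smallsetminus\n^2$ for the maximal ideal
$\n$ of $V[[x]]$. (In equal characteristic take $V=k[[\xi]]$.)

Let $F$ and $G$ be the resolutions of $M$ and $N$ from \S\ref{sec:rees}, and
let $K=F\otimes_RG$, with differential $\partial$. Each $K[x_j^{-1}]$ is
contractible, so $x_j^m=\partial h_j+h_j\partial$ for some $m\ge1$ and
homotopies $h_j$. Lift the matrices $\partial_F,\partial_G,h_j$ to $V[[x]]$. Then
\[
 \partial_F^2=\xi A,\qquad \partial_G^2=\xi B,\qquad
 x_j^m-\partial h_j-h_j\partial=\xi C_j
\]
for certain matrices $A,B,C_j$. View these as polynomial equations over $V[x]$
whose unknowns are $\xi$ and all matrix entries. Artin's theorem
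\cite[Theorem~1.10]{Artin} says that for every $n$ they have a solution in the
henselization of $V[x]$ at $\n\cap V[x]$ that agrees with the given one modulo
$\n^n$. This solution lies in a local ring with residue field $k$ of an
\'etale $V[x]$-algebra. Let $(R',\m')$ be the quotient of that ring by the new
value of $\xi$. We obtain complexes $F',G'$ over $R'$ that agree with $F,G$
over $R'/\m'^n=R/\m^n$, and each $x_j^m$ is null-homotopic on
$K'=F'\otimes G'$.

Take $n\ge2$ larger than $dm$ and than all twists $a$ in $\tF$ and
$\widetilde G$. Then $R'$ is regular with regular parameters $x_1,\ldots,x_d$.
If $f\in\m^{a-a'}$ is an entry of $F$, the corresponding entry $f'$ lies in
$\m'^{a-a'}$, and the elements $f'u^{a'-a}$ define a graded complex $\tF'$ over
$\widetilde{R'}$ with $\tF'/u\tF'=\tF/u\tF$. Hence $u$ is surjective on
$H_q(\tF')$ for $q>0$ and injective on $H_0(\tF')$. By Nakayama's lemma
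$H_q(\tF')=0$ for $q>0$. Since $H_0(\tF')$ is generated in degree zero and has
no $u$-torsion, it is the Rees module of $M'=H_0(F')$. Thus $F'$ resolves
$M'$, and $\gr_{\m'}M'\cong\gr_\m M$. The same applies to $N'=H_0(G')$.

Finally, let $I=(x_1^m,\ldots,x_d^m)$. The complex $K/IK$ is quasi-isomorphic
to the tensor product of $K$ with the Koszul complex on the $x_j^m$. Because
of the homotopies, this product is isomorphic to
$\bigoplus_iK[i]^{\binom di}$. Therefore
\[
 \sum_q\ell\bigl(H_q(K/IK)\bigr)t^q=(1+t)^d\sum_q\ell\bigl(H_q(K)\bigr)t^q,
\]
and likewise for $K'$. As $n>dm$, we have $K/IK\cong K'/IK'$, so $H_q(K)$ and
$H_q(K')$ have the same length.
\end{proof}

\section{Gabber's inequality}
\label{sec:gabber}

Let $Z$ be a proper $R$-scheme with closed fiber $Z_k$. For a complex $K$ on
$Z$ with bounded coherent cohomology supported on $Z_k$, put
\[
 \chi_Z(K)=\sum_q(-1)^q\,\ell_R\bigl(H^q(Z,K)\bigr).
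\]
The next result is the core of Gabber's proof of nonnegativity
\cite{Berthelot,Hochster}; compare \cite[Theorem~12.1]{Fulton}.
Our presentation of its proof follows \cite[\S4.1]{Lau}.

\begin{proposition}
\label{prop:gabber}
Let $\iota:Z\to W$ be a regular closed immersion of codimension $r$ into an
$R$-scheme of finite type. Assume that the restriction of its normal bundle
$E$ to each reduced irreducible component of $Z_k$ is globally generated. Let
$\MMM$ be a coherent sheaf on $W$ with $Z\cap\Supp\MMM\subseteq Z_k$, and put
$\rho=\max_{z\in Z}\dim\MMM_z$. Then $\chi_Z(\LL\iota^*\MMM)$ is nonnegative
if $\rho\le r$, and zero if $\rho<r$.
\end{proposition}

\begin{proof}
Let $\III$ be the ideal of $Z$ and $\sigma:Z\to E=\Spec_Z\gr_\III\OOO_W$ the
zero section. We first show that
\begin{equation}
\label{eq:deformation}
 \chi_Z(\LL\iota^*\MMM)=\chi_Z(\LL\sigma^*\gr_\III\MMM).
\end{equation}
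Put $W'=\Spec_W\OOO_W[\tau,\III/\tau]$ and
$\MMM'=\bigoplus_{n\in\ZZ}\III^n\MMM\,\tau^{-n}$. The ideal generated by
$\III/\tau$ defines a regular immersion $\iota':Z\times\Aff^1\to W'$ that
specializes to $\iota$ at $\tau=1$ and to $\sigma$ at $\tau=0$
\cite[\S5.1]{Fulton}. For $\gamma=1,0$, the element $\tau-\gamma$ is a
nonzerodivisor on $\OOO_{W'}$, $\OOO_Z[\tau]$ and $\MMM'$. So the two sides of
\eqref{eq:deformation} are the Euler characteristics of the cones of
$\tau-\gamma$ on $\RR\Gamma(Z\times\Aff^1,\LL\iota'^*\MMM')$. This complex has
finitely many nonzero cohomology modules $H$, each finite over $R[\tau]$ and
killed by a power of $\m$. For such modules the number
\[
 \ell\bigl(\coker(\tau-\gamma\mid H)\bigr)
 -\ell\bigl(\ker(\tau-\gamma\mid H)\bigr)
\]
does not depend on $\gamma$: it is additive in $H$, and if $\m H=0$ it is the
rank of $H$ over $k[\tau]$. This proves \eqref{eq:deformation}.

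A Noetherian local ring has the same dimension as its associated graded ring
for any proper ideal \cite[Theorem~15.7]{Matsumura}. Applied to the local rings
of $\OOO_W/\Ann\MMM$, this gives $\dim\Supp\gr_\III\MMM\le\rho$. Moreover, a
power of $\m$ kills $\gr_\III\MMM$. So this sheaf has a finite filtration in
which each quotient is a coherent sheaf $\GGG$ on $E|_D$ for some reduced
component $D$ of $Z_k$. The Koszul complex shows that $\LL\sigma^*\GGG$ can be
computed on $E|_D$, and it suffices to prove the assertions for
$\chi_D(\LL\sigma^*\GGG)$.

Choose a surjection of vector bundles $D\times_k\Aff^n_k\to E|_D$. It is flat
of relative dimension $n-r$. Hence the pullback $\GGG'$ of $\GGG$ has support of
dimension at most $n+\rho-r$, and its derived restriction to $D\times\{0\}$ is
$\LL\sigma^*\GGG$. As $D$ is proper, $\RR\Gamma(D\times\Aff^n,\GGG')$ is a
perfect complex over the coordinate ring of $\Aff^n_k$. Its derived fibers at
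the origin and at the generic point $\eta$ have the same Euler characteristic,
so
\[
 \chi_D(\LL\sigma^*\GGG)=\sum_q(-1)^q\dim_{k(\eta)}H^q(D_\eta,\GGG'_\eta).
\]
If $\rho\le r$, then $\GGG'_\eta$ has finite support and only $H^0$
contributes. If $\rho<r$, then $\GGG'_\eta=0$.
\end{proof}

\section{Global generation via normal crossings}
\label{sec:embedding}

In this section $R$ is geometric, $k$ is algebraically closed, and $N=R/Q$ for
a prime $Q\ne\m$.

\subsection{The alteration}
\label{subsec:alteration}

We use de Jong's theorem \cite[Theorems~4.1 and~6.5]{deJong} in the following
form. Given an effective Cartier divisor on an integral separated scheme of
finite type over a complete discrete valuation ring, there is a projective,
surjective, generically finite morphism from a regular integral scheme on which
the pullback of the divisor has strict normal crossings support.

Let $B$ be the blowup of $\Spec N$ at the closed point. Its exceptional divisor
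is $B_k=\Proj\gr_\m N$. Applying the theorem to a finite type model of
$(B,B_k)$ and localizing, we get an alteration $g:Z\to B$, where $Z$ is
regular, integral and projective over $R$. Let $\delta$ be its degree. The
closed fiber of $Z$ is the divisor
\[
 Z_k=g^*B_k=m_1D_1+\dots+m_sD_s,\qquad s\ge1,\quad m_i\ge1.
\]
At each point of $Z$, the equations of the prime divisors $D_i$ through that
point are part of a regular system of parameters. In particular, each $D_i$ is
smooth over $k$.

Let $u$ be the canonical section of $L=\OOO_Z(Z_k)$ and put $v_j=x_j/u$. This
is a factorization on $Z$. The $v_j$ have no common zero, because the $x_j$
generate the ideal of $Z_k$.

\subsection{The ambient scheme}

\begin{proposition}
\label{prop:embedding}
There is a regular closed immersion $\iota:Z\to W$ into an $R$-scheme of finite
type such that
\begin{enumerate}
\item the factorization on $Z$ is the restriction of a flat factorization on $W$;
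\item the restriction of the normal bundle of $\iota$ to each $D_i$ is globally
generated.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.}
Choose a very ample line bundle $\HHH$ on $Z$ such that all $\HHH(D_i)$ are
globally generated. Sections of $\HHH,\HHH(D_1),\ldots,\HHH(D_s)$ embed $Z$ into
a product $\PP=\PP^{n_0}_R\times_R\dots\times_R\PP^{n_s}_R$. The line bundle
$L_i=\pr_i^*\OOO(1)\otimes\pr_0^*\OOO(-1)$ on $\PP$ extends $\OOO_Z(D_i)$. So
$\bigotimes_iL_i^{m_i}$ extends $L$, and we denote it by $L$ again. Let
$T\to\PP$ be the total space of
\[
 L_1\oplus\dots\oplus L_s\oplus(L^{-1})^{\oplus d},
\]
with tautological sections $u_1,\ldots,u_s,v_1,\ldots,v_d$. Put
$u=u_1^{m_1}\cdots u_s^{m_s}$ and
\[
 W=\{x_1=uv_1,\ \ldots,\ x_d=uv_d\}\subseteq T.
\]
The canonical sections of the $\OOO_Z(D_i)$ and the sections $v_j$ on $Z$ lift
$Z\to\PP$ to a closed immersion $\iota:Z\to W$. By construction, $(L,u,v)$ is a
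factorization on $W$ extending the one on $Z$.

\emph{Flatness.}
Over a standard affine chart of $\PP$ with coordinates $y$, all $L_i$ are
trivial, and $W$ is the spectrum of
$S\otimes_{\ZZ[u]}\ZZ[u_1,\ldots,u_s,y]$. This is a free $S$-module, with basis
the monomials not divisible by $u_1^{m_1}\cdots u_s^{m_s}$. Hence (1) holds.

\emph{Regularity.}
The scheme $T$ is smooth over $R$, and locally on $T$ we have an equality of
ideals
\[
 (u_i,\ x_1-uv_1,\ \ldots,\ x_d-uv_d)=(u_i,\ x_1,\ \ldots,\ x_d).
\]
So the zero scheme $W_i$ of $u_i$ in $W$ is the subbundle $u_i=0$ of $T_k$. It
is smooth over $k$ and has codimension $d+1$ in $T$. At each point of $W_i$,
the $d+1$ generators on the left are therefore part of a regular system of
parameters of $T$. Thus $W$ is regular at these points, and $W_i$ is a Cartier
divisor in $W$ with $Z\cap W_i=D_i$. As $Z$ is proper over $R$, each of its
points specializes into some $D_i$. So $W$ is regular along $Z$, and $\iota$ is
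a regular immersion.

\emph{Global generation.}
Let $E$ be the normal bundle of $\iota$. The conormal bundle of $D_i$ in $W_i$
is a quotient of $E^\vee|_{D_i}$ of the same rank. Hence $E|_{D_i}$ is the
normal bundle of $D_i$ in $W_i$, and its fiber at a closed point $z$ is the
quotient of tangent spaces $\Theta_zW_i/\Theta_zD_i$. We show that global
vector fields on $W_i$ span this quotient.

The $k$-group
\[
 \Bigl(\prod_{\nu=0}^s\GL_{n_\nu+1}\Bigr)\times\GG_m^s\times\GL_d
\]
acts on $T_k$. The first factor acts on the projective spaces and their
bundles $\OOO(1)$, the second scales $u_1,\ldots,u_s$, and the third acts
linearly on $(v_1,\ldots,v_d)$. Every $W_l$ is stable, so the Lie algebra gives
vector fields on $T_k$ that are tangent to all $W_l$. Put
$J=\{l\mid z\in D_l\}$. The values of these vector fields at $z$ lie in
\[
 U=\bigcap_{l\in J}\ker(du_l)\subseteq\Theta_zT_k.
\]
They span $U$. Indeed, the first factor gives all tangent directions of the
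base $\PP_k$. The second gives $\partial/\partial u_l$ for $l\notin J$, since
$u_l(z)\ne0$. The third gives all $\partial/\partial v_j$, since
$(v_1(z),\ldots,v_d(z))\ne0$.

By the normal crossings condition, the $du_l$ with $l\in J\smallsetminus\{i\}$
are linearly independent on $\Theta_zD_i$. Their common kernel in
$\Theta_zW_i$ is $U$. Hence $U+\Theta_zD_i=\Theta_zW_i$, which proves (2).
\end{proof}

\section{Positivity via the blowup formula}
\label{sec:positivity}

Let $M$, $c$, $F$ and $\tF$ be as in \S\ref{sec:rees}. For a finite $R$-module
$N$ of dimension at most $c$, put $e_c(N)=e(N)$ if $\dim N=c$ and $e_c(N)=0$
otherwise. The function $e_c$ is additive in short exact sequences.

\begin{lemma}
\label{lem:blowup}
Let $R$, $N=R/Q$ and $Z$ be as in \S\ref{sec:embedding}. Assume that
$M\otimes_RN$ has finite length and that $b=\dim N\le c$. Then $F\otimes_R\OOO_Z$
and $\tF_Z$ are exact outside $Z_k$, and
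\[
 \chi_Z(F\otimes_R\OOO_Z)=\delta\,e(M)\,e_c(N)+\chi_Z(\tF_Z).
\]
\end{lemma}

\begin{proof}
The maps $u^a:\OOO_Z\to L^a$ define an injection of complexes
$F\otimes_R\OOO_Z\to\tF_Z$, which is an isomorphism on $Z\smallsetminus Z_k$.
This open set maps to the complement of $\Supp M$, where $F$ is locally split
exact. This gives the first assertion.

The projective $k$-scheme $Z_k$ has dimension $b-1$. By Riemann--Roch
\cite[Example~18.3.6]{Fulton}, $\chi_Z(L^{-n}|_{Z_k})$ is a polynomial in $n$
of degree at most $b-1$, and the coefficient of $n^{b-1}/(b-1)!$ is the degree
of the cycle $[Z_k]$ with respect to $L^{-1}=g^*\OOO_B(1)$. The projection
formula \cite[Proposition~2.3(c) and \S20.1]{Fulton} gives
$g_*[Z_k]=\delta[B_k]$, and $B_k=\Proj\gr_\m N$ has degree $e(N)$. So this
coefficient is $\delta e(N)$. Consequently the polynomial $P$ defined by
\[
 P(0)=0,\qquad P(n+1)-P(n)=\chi_Z(L^{-n}|_{Z_k})
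\]
has leading term $\delta e(N)n^b/b!$.

The cokernel of $u^a:\OOO_Z\to L^a$ has a filtration with quotients
$L^j|_{Z_k}$ for $1\le j\le a$, so its Euler characteristic is $-P(-a)$.
Lemma~\ref{lem:hilbert} now gives
\[
 \chi_Z(F\otimes_R\OOO_Z)-\chi_Z(\tF_Z)
 =\sum_{q,a}(-1)^q\beta_{qa}P(-a)=\delta\,e(M)\,e_c(N).\qedhere
\]
\end{proof}

\begin{theorem}
\label{thm:main}
Let $R$ be any regular local ring, $d=\dim R$, and let $M,N$ be nonzero finite
$R$-modules with $\ell_R(M\otimes_RN)<\infty$. If $\dim M+\dim N=d$, then
\[
 \chi^R(M,N)\ge e(M)\,e(N)>0.
\]
If $\dim M+\dim N<d$, then $\chi^R(M,N)=0$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:approximation} reduces us to the case where $R$ is geometric and
$k$ is algebraically closed. Fix $M$ and put $c=d-\dim M$. We prove by
induction on $b=\dim N\le c$ that
\[
 \varepsilon(N)=\chi^R(M,N)-e(M)\,e_c(N)
\]
is nonnegative, and zero if $b<c$. As $\varepsilon$ is additive, a prime
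filtration reduces this to $N=R/Q$ with $Q$ prime. If $b=0$, then $N=k$ and
$\chi^R(M,k)=\sum(-1)^q\beta_{qa}$, so $\varepsilon(k)=0$ by
Lemma~\ref{lem:hilbert} with $P=1$.

Let $b>0$, and choose $Z$ as in \S\ref{subsec:alteration}. The finite
$R/Q$-module $H^q(Z,\OOO_Z)$ has rank $\delta$ for $q=0$ and rank zero for
$q>0$. By induction, $\chi^R(M,-)$ vanishes on finite $R/Q$-modules of rank
zero. Since $\RR\Gamma(Z,F\otimes_R\OOO_Z)=F\otimes_R\RR\Gamma(Z,\OOO_Z)$, we get
\[
 \chi_Z(F\otimes_R\OOO_Z)
 =\sum_q(-1)^q\chi^R\bigl(M,H^q(Z,\OOO_Z)\bigr)=\delta\,\chi^R(M,N).
\]
Lemma~\ref{lem:blowup} therefore says that
$\delta\,\varepsilon(N)=\chi_Z(\tF_Z)$.

Take $\iota:Z\to W$ from Proposition~\ref{prop:embedding}, and let $r$ be its
codimension. By Lemma~\ref{lem:flat}, $\tF_W$ resolves a coherent sheaf $\MMM$
whose support has codimension at least $c$. Thus $\LL\iota^*\MMM=\tF_Z$. This
complex is exact outside $Z_k$, so $Z\cap\Supp\MMM\subseteq Z_k$. For $z\in Z$
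we have
\[
 \dim\MMM_z\le\dim\OOO_{W,z}-c=r+\dim\OOO_{Z,z}-c\le r+b-c.
\]
By Proposition~\ref{prop:gabber}, $\chi_Z(\tF_Z)$ is nonnegative, and it is zero
if $b<c$.
\end{proof}

\begin{example}
Here is the construction for a cusp and its tangent in a ramified ring. Let $V$
be the ring of Witt vectors of an algebraically closed field of characteristic
$p$, and put
\[
 R=V[x,y]_{(p,x,y)}/(xy-p),\qquad M=R/(y),\qquad N=R/(y^2-x^3).
\]
We can take $Z=\Spec V[t]/(t^5-p)$ with $x=t^2$ and $y=t^3$, so that $\delta=1$
and $Z_k=2D_1$. The projective spaces can be omitted here. The scheme $W$ is
given by $x=u_1^2v_1$ and $y=u_1^2v_2$ in $\Aff^3_R$, its divisor $u_1=0$ is
$\Aff^2_k$, and $Z$ is embedded by $(u_1,v_1,v_2)=(t,1,t)$. The sheaf $\MMM$ is
$\OOO_W/(v_2)$, so $\chi_Z(\LL\iota^*\MMM)=1$. This is the difference between
$\chi^R(M,N)=3$ and $e(M)e(N)=2$.
\end{example}

\end{document}
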